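# The Belavin–Drinfeld theorem for dynamical r-matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the solutions of the classical dynamical Yang–Baxter equation with spectral parameter and nonzero coupling constant, for a complex simple Lie algebra and any subspace of a Cartan subalgebra as base. This solves a problem of Etingof and Varchenko. Every solution is elliptic, trigonometric or rational. Up to gauge, the first two kinds are given by explicit formulas attached to affine Dynkin diagrams, and the third by Lagrangian subalgebras of finitely many finite-dimensional Lie algebras. When the base is an arbitrary subalgebra, every elliptic or trigonometric solution is generically induced from one on this list. The invariant behind these results is the vertex Lie algebra of the dual Poisson groupoid.

*Keywords:* dynamical $r$-matrices, duality, Lagrangian subalgebras, Belavin–Drinfeld triples.

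## 1. Introduction.

Belavin and Drinfeld [BD1] proved that a nondegenerate solution $r(z)$ of the classical Yang–Baxter equation for a complex simple Lie algebra $\mathfrak g$ is elliptic, trigonometric or rational. They listed the solutions of the first two kinds, and Stolin [St] reduced the third kind to finite-dimensional data. Felder's classical dynamical Yang–Baxter equation (CDYBE) [F] concerns functions $r(\lambda,z)$ of a further variable $\lambda\in\mathfrak l^*$. Here $\mathfrak l\subset\mathfrak g$ is a subalgebra, which we call the base.

Etingof and Varchenko [EV] interpreted (CDYBE) in terms of Poisson groupoids and treated its classification when $\mathfrak l$ is a Cartan subalgebra. Their paper ends with two problems. These ask for all solutions with nonzero coupling constant when $\mathfrak l$ is any subspace of a Cartan subalgebra, without spectral parameter (Problem 1) and with it (Problem 2). Schiffmann [S] answered the first, under nondegeneracy assumptions on $\mathfrak l$, by means of generalized Belavin–Drinfeld triples. For the second, many solutions have been constructed [ES1, FGP, LOSZ]. Etingof noted in [E] that the classification had not been worked out, and we know of no later solution.

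Our starting point is duality. Li and Parmentier [LP] showed that the Lie algebroid dual to a dynamical Poisson groupoid is transitive, and they computed its vertex Lie algebra from the known $r$-matrices without spectral parameter. We go in the opposite direction. With a spectral parameter, the vertex Lie algebra is a Lagrangian subalgebra of the Laurent series with coefficients in $\mathfrak g$. We classify these subalgebras first and then recover the $r$-matrices.

There are three main results. The first is the trichotomy (Theorem 3.1.2 and Corollary 3.1.3). For any base, a solution determines a projective curve on which $dz$ is a differential without zeros. The solution is elliptic, trigonometric or rational according as $dz$ has no pole, two simple poles or one double pole.

The second is the solution of Problem 2 (Theorem 5.1.1). If $\mathfrak l$ lies in a Cartan subalgebra, then near every point a solution is equivalent to one of the following:

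- a trigonometric solution (4.1.3), attached to an isometry between proper subdiagrams of a possibly twisted affine Dynkin diagram;
- an elliptic solution (4.2.1), attached to a symmetry of the whole diagram;
- a rational solution (4.3.1), attached to a Lagrangian subalgebra of a finite-dimensional Lie algebra.

The Killing form may be degenerate on $\mathfrak l$, and $\mathfrak l$ need not contain a regular element. We allow $r$ to depend on two spectral variables, and we prove that a gauge transformation makes it depend on their difference only.

The third result concerns arbitrary subalgebras (Theorem 5.2.3). A base carries an elliptic or trigonometric solution only if its generic coadjoint stabilizer lies in a Cartan subalgebra of $\mathfrak g$. Every such solution is generically induced from one on the above list. The only solutions for which we give no normal form are the rational ones whose base violates this condition on stabilizers.

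Several ideas are borrowed. Lagrangian subalgebras were related to dynamical $r$-matrices without spectral parameter in [LX, KS], and Theorem 2.3.2 is an analytic counterpart of uniqueness theorems in [EV, ES2]. For $\mathfrak l=0$, the passage to a curve goes back to Cherednik and was developed in [BG, A]. The use of polynomial identities in that passage is due to Ostapenko (see [A]), and orders in loop algebras are used in [St, AM]. Our trigonometric and elliptic formulas are modelled on those of [S, ES1, FGP]. What is new is above all that no other solutions exist.

Section 2 introduces the vertex Lie algebra and shows that it determines the solution when the base lies in a Cartan subalgebra. Section 3 proves the trichotomy. Section 4 constructs the three families and characterizes their vertex algebras. The classification theorems are in Section 5, and three calculations are left to the Appendix.

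## 2. The vertex Lie algebra of a dynamical r-matrix.

### 2.1. Preliminaries.

Let $\mathfrak g$ be a complex simple Lie algebra with Killing form $(\,,)$ and Casimir tensor $\Omega$. Let $\mathfrak l\subset\mathfrak g$ be a subalgebra with basis $(h_i)$, let $(v_i)$ be the dual basis, and write $\partial_i=\partial_{v_i}$. We put $ad^*_h\lambda=\lambda\circ ad_h$ and $\mathfrak l_\lambda=\{h\in\mathfrak l: ad^*_h\lambda=0\}$. A subalgebra is *toral* if it lies in a Cartan subalgebra of $\mathfrak g$.

**Definition 2.1.1.** *Let $U\subset\mathfrak l^*$ be open and connected. An $r$-matrix with base $\mathfrak l$ is a $\mathfrak g\otimes\mathfrak g$-valued function*
$$r(\lambda;x,y)=\frac{\Omega}{x-y}+r_0(\lambda;x,y),$$
*with $r_0$ holomorphic near $U\times\{0\}\times\{0\}$, such that*

(a) $r^{21}(\lambda;y,x)=-r(\lambda;x,y)$;

(b) $\partial_{ad^*_h\lambda}r+[h\otimes1+1\otimes h,r]=0$ *for all* $h\in\mathfrak l$;

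(c) *with $r^{jk}$ evaluated at $(\lambda;x_j,x_k)$,*
$$[r^{12},r^{13}]+[r^{12},r^{23}]+[r^{13},r^{23}]=\sum_i\big(h_i^{(1)}\partial_ir^{23}+h_i^{(2)}\partial_ir^{31}+h_i^{(3)}\partial_ir^{12}\big).\tag{2.1.1}$$

**Caveat.** The sign of the right side is opposite to that of [EV]. Their solutions $r(\lambda,z)=\epsilon\Omega/z+O(1)$ with $\epsilon\ne0$ become $r$-matrices in our sense on passing to $\epsilon^{-1}r(-\lambda/\epsilon,x-y)$.

The definition is stable under automorphisms of $\mathfrak g$ and under the *dilations* $r\mapsto\kappa\,r(\kappa\lambda;\kappa x,\kappa y)$. For abelian $\mathfrak l$ it is also stable under translations of $\lambda$.

Let $F$ be the field of meromorphic germs at $z=0$, let $D=\mathfrak g\otimes F$, and let $P\subset D$ be the subalgebra of holomorphic germs. Put
$$\langle a,b\rangle=\operatorname{Res}_{z=0}(a,b)\,dz,\qquad \iota^*:D\to\mathfrak l^*,\quad (\iota^*a)(h)=\langle a,h\rangle .$$
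A subspace is *Lagrangian* if it equals its orthogonal, as $P$ does. The group $\mathcal G$ of holomorphic germs $z\mapsto g(z)\in\operatorname{Aut}\mathfrak g$ acts on $D$, preserving $P$ and $\langle\,,\rangle$. A map $t\mapsto a(t)\in D$ is called holomorphic if, locally in $t$, some $z^Na(t,z)$ is holomorphic near $z=0$.

Suppose that $r$ satisfies (a) and (b). Contracting in the second factor, set
$$(\pi_\lambda a)(x)=\operatorname{Res}_{y=0}\big(r(\lambda;x,y),a(y)\big)_2\,dy .$$
Then $\pi_\lambda P=0$, and $\pi_\lambda a$ has the same polar part as $a$. So $\pi_\lambda$ is the projection onto a complement $C_\lambda$ of $P$, and (a) says that $C_\lambda$ is isotropic. Define
$$E_\lambda=\{(\iota^*c+ad^*_h\lambda,\;h,\;h+c):h\in\mathfrak l,\ c\in C_\lambda\}\subset\mathfrak l^*\oplus\mathfrak l\oplus D .$$
This space is spanned by the vectors $k_h=(ad_h^*\lambda,h,h)$ and $\hat c=(\iota^*c,0,c)$. It is isotropic for the form
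$$\langle(v,h,a),(v',h',a')\rangle=\langle a,a'\rangle-v(h')-v'(h).$$
It follows that, for sections $e_j=(w_j,\cdot\,,a_j)$ of $E$, the expression
$$\Upsilon(e_1,e_2,e_3)=\langle[a_1,a_2],a_3\rangle+\sum_{\rm cyc}\langle\partial_{w_1}e_2,e_3\rangle$$
is alternating and linear over functions of $\lambda$.

**Lemma 2.1.2.** *The vectors $k_h$ lie in the kernel of $\Upsilon$. Equation (2.1.1) holds if and only if $\Upsilon=0$.*

The proof is in Appendix A1. The bundle $E$ is the analogue, with $P$ in place of $\mathfrak g$, of the dynamical Lie algebroid of [LP]. Its anchor is the first projection, and we now name the kernel of the anchor.

**Definition 2.1.3.** *The vertex Lie algebra of an $r$-matrix at $\lambda$ is*
$$\mathcal V_\lambda=\{h+c:\ h\in\mathfrak l,\ c\in C_\lambda,\ \iota^*c+ad^*_h\lambda=0\}\subset D .$$

### 2.2. Transport of the vertex algebra.

In this subsection $r$ is an $r$-matrix with arbitrary base.

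**Proposition 2.2.1.**

(a) *$\mathcal V_\lambda$ is a Lagrangian subalgebra of $D$, with $\mathcal V_\lambda\cap P=\mathfrak l_\lambda$ and $\mathcal V_\lambda+P\supset\ker\iota^*$.*

(b) *Let $\lambda(t)\in U$ and $c(t)\in C_{\lambda(t)}$ be holomorphic on a disc about $0$, with $\iota^*c=\dot\lambda$. Then $\nabla=\frac d{dt}+ad\,c$ preserves the holomorphic sections of $\mathcal V_{\lambda(t)}$.*

(c) *If $b(t)\in D$ is holomorphic and $(\nabla^kb)(0)\in\mathcal V_{\lambda(0)}$ for all $k\ge0$, then $b(t)\in\mathcal V_{\lambda(t)}$ for all $t$.*

Proof. The space $\mathcal V_\lambda$ is isotropic because $E_\lambda$ is. Let $p+c'\in P\oplus C_\lambda$ be orthogonal to it. Then $p$ is orthogonal to $(C_\lambda\cap\ker\iota^*)+P=\ker\iota^*$, so $p\in\mathfrak l$. Every $h\in\mathfrak l$ occurs in some $h+c\in\mathcal V_\lambda$, and pairing with this element gives $(\iota^*c'+ad^*_p\lambda)(h)=0$. Hence $p+c'\in\mathcal V_\lambda$, and $\mathcal V_\lambda$ is Lagrangian. The statements involving $P$ are immediate.

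Every vector of $\mathcal V_\lambda$ lies on a holomorphic section $h+\pi_\lambda a(\lambda)$ with $a(\lambda)$ affine in $\lambda$. If $e_2,e_3$ are sections of $E$ with zero anchor, then $\Upsilon=0$ reads
$$\langle\partial_{w_1}a_2+[a_1,a_2],a_3\rangle=0 .$$
For $w_1=0$ this shows that $\mathcal V_\lambda$ is a subalgebra. For $e_1=\hat c$ it gives (b) for sections pulled back from $U$. Such sections span the fibres, and $\frac d{dt}\langle a,b\rangle=\langle\nabla a,b\rangle+\langle a,\nabla b\rangle$, so (b) holds in general.

In (c), the same identity shows that $\langle a,b\rangle$ has zero Taylor series for every section $a$ of $\mathcal V_{\lambda(t)}$. ∎

**Lemma 2.2.2.** *Let $\lambda_0\in U$ and let $\xi(t)\in D$ be holomorphic. For small $t$ the system*
$$\dot\lambda=\iota^*(g^{-1}\xi),\qquad \dot g=-g\circ ad\big((1-\pi_\lambda)g^{-1}\xi\big),\qquad\lambda(0)=\lambda_0,\quad g(0)=1\tag{2.2.1}$$
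*has a solution with $g(t)\in\mathcal G$, holomorphic in $t$ and in any parameters. With $c=\pi_\lambda g^{-1}\xi$, we have $g\nabla g^{-1}=\frac d{dt}+ad\,\xi$.*

Proof. Work in the Banach algebra of bounded holomorphic $\operatorname{End}\mathfrak g$-valued functions on a small disc $|z|<\varepsilon$. The pole order of $\xi$ is bounded, and $\pi_\lambda a$ depends only on the polar part of $a$. So the right sides of (2.2.1) are holomorphic in $(t,\lambda,g)$ near $(0,\lambda_0,1)$, and Cauchy's theorem applies. For each $z$, the second equation keeps $g(t,z)$ in $\operatorname{Aut}\mathfrak g$. The last assertion follows by differentiation. ∎

**Corollary 2.2.3.** *Let $\gamma(t)=\prod_j\exp(t\,ad\,\xi_j)$ be a finite product with each $\xi_j\in D$ nilpotent. For small $t$, the algebra $\gamma(t)\mathcal V_{\lambda_0}$ is $\mathcal G$-conjugate to $\mathcal V_\lambda$ for some $\lambda\in U$.*

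Proof. Define $\xi$ by $\dot\gamma\gamma^{-1}=-ad\,\xi$ and solve (2.2.1). For $b\in\mathcal V_{\lambda_0}$ we have $\nabla(g^{-1}\gamma b)=0$. Thus $g^{-1}\gamma\mathcal V_{\lambda_0}\subset\mathcal V_{\lambda(t)}$ by Proposition 2.2.1(c), and both sides are Lagrangian. ∎

### 2.3. Toral bases.

We now assume that $\mathfrak l$ is toral, so that $\mathcal V_\lambda=\mathfrak l\oplus(C_\lambda\cap\ker\iota^*)$.

A *gauge transformation* is a holomorphic germ $g(\lambda,z)$ with values in the automorphisms of $\mathfrak g$ that fix $\mathfrak l$ pointwise. Write $(\partial_ig)g^{-1}=ad\,\theta_i$ and set
$$r^g=(g(x)\otimes g(y))\,r+\sum_i\big(h_i\otimes\theta_i(y)-\theta_i(x)\otimes h_i\big).$$
This is a left action. With $\theta(v)=\sum v(h_i)\theta_i$ and $\theta^*a=\sum\langle\theta_i,a\rangle h_i$, it reads
$$\pi^g=g\pi g^{-1}+\theta^*-\theta\iota^*.\tag{2.3.1}$$

**Lemma 2.3.1.** *If $r$ is an $r$-matrix, so is $r^g$, and its vertex algebra is $g\mathcal V_\lambda$.*

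The proof is in Appendix A2.

**Theorem 2.3.2.** *Two germs of $r$-matrices at $\lambda_0$ are gauge equivalent if and only if their vertex algebras at $\lambda_0$ are conjugate by an element of $\mathcal G$ fixing $\mathfrak l$ pointwise.*

Proof. By Lemma 2.3.1 it is enough to show that germs $r,\tilde r$ with the same $\mathcal V_{\lambda_0}$ are equivalent. Choose a linear map $v\mapsto\tilde v$ from $\mathfrak l^*$ to a Cartan subalgebra containing $\mathfrak l$, with $(\tilde v,h)=v(h)$ for $h\in\mathfrak l$. Put $\nu v=\tilde v/z$. We first arrange that
$$\nu\mu\in C_{\lambda_0+\mu}\quad\text{for all small }\mu,\tag{2.3.2}$$
using gauge transformations equal to $1$ at $\lambda_0$.

Solve (2.2.1) with $\xi=\nu\mu$. Since $\pi_\lambda$ commutes with $ad\,\mathfrak l$, so does $g(t)$. Hence $g(t)$ fixes $\mathfrak l$, and $\lambda(t)=\lambda_0+t\mu$. The solution depends only on $t\mu$, so it defines a gauge transformation, with $\theta(\mu)=-g(1-\pi)g^{-1}\nu\mu$ at $\lambda_0+\mu$. By (2.3.1),
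$$\pi^g\nu\mu=\nu\mu+\varphi(\mu),\qquad\varphi(\mu)\in\mathfrak l,\quad\varphi(0)=0 .$$
Isotropy gives $\mu(\varphi(\mu))=0$. Let $\varphi=\sum\varphi_k$ be the expansion into homogeneous parts, and put $f=\sum\varphi_k/(k+1)$. Then
$$\partial_\mu f-\sum_i\mu(\partial_if)h_i=\varphi ,$$
so by (2.3.1) the further gauge transformation $\exp(ad\,f)$ removes $\varphi$.

Now let $r$ and $\tilde r$ both satisfy (2.3.2). Letting $\mu\to0$ along rays gives $\nu(\mathfrak l^*)\subset C_{\lambda_0}$, and therefore
$$C_{\lambda_0}=\nu(\mathfrak l^*)\oplus\big(\mathcal V_{\lambda_0}\cap\nu(\mathfrak l^*)^\perp\big).$$
So $r$ and $\tilde r$ agree at $\lambda_0$. Suppose that $r\neq\tilde r$. Let $\delta$ be the lowest homogeneous term of $r-\tilde r$ in $\mu$, of degree $k\geq1$, viewed as a skew bilinear form on $D$. The terms of degree $k-1$ in (2.1.1), together with (2.3.2), give
$$\sum_{\rm cyc}(\partial_{\iota^*a}\delta)(b,c)=0,\qquad\delta(\nu\mu,\cdot)=0 .$$
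Put $a=\nu\mu$ in the first identity and use the derivative of the second. This yields
$$k\,\delta(b,c)+\delta(\nu\iota^*b,c)+\delta(b,\nu\iota^*c)=0 .$$
The operator $\nu\iota^*$ is idempotent. Taking $b,c$ in its eigenspaces, we get $\delta=0$, a contradiction. ∎

The next result extends [BD2]. It is proved in Appendix A3.

**Proposition 2.3.3.** *Every germ of an $r$-matrix with toral base is gauge equivalent to one that depends only on $\lambda$ and $x-y$.*

To construct solutions we shall use the following criterion.

**Lemma 2.3.4.** *Let $r$ satisfy (a) and (b) of Definition 2.1.1. Suppose we are given*

(i) *a linear map $n:\mathfrak l^*\to\bigcap_\lambda C_\lambda$ with commuting values and $\iota^*n=\mathrm{id}$;*

(ii) *isotropic subalgebras $\mathcal W_\lambda\subset D$ containing $\mathfrak l$ and $C_\lambda\cap\ker\iota^*$, such that each $\partial_v+ad\,n(v)$ maps sections of $C\cap\ker\iota^*$ into $\mathcal W$.*

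*Then $r$ is an $r$-matrix and $\mathcal V_\lambda=\mathcal W_\lambda$.*

Proof. By Lemma 2.1.2 it suffices to evaluate $\Upsilon$ on sections $\hat c$, where $c$ either equals some $n(v)$ or lies in $\ker\iota^*$. With at most one argument of the first kind, $\Upsilon$ vanishes by (ii). With two, it equals $\langle\partial_wc,n(v)\rangle=\partial_w\langle c,n(v)\rangle=0$. With three, it vanishes by (i). Finally, the isotropic space $\mathcal W_\lambda$ contains the Lagrangian space $\mathcal V_\lambda$. ∎

## 3. The trichotomy.

### 3.1. The curve of a Lagrangian subalgebra.

Call a Lagrangian subalgebra $\mathcal V\subset D$ *Fredholm* if $\mathcal V\cap P$ and $D/(\mathcal V+P)$ are finite-dimensional. Vertex algebras are Fredholm by Proposition 2.2.1. We attach a curve to such a $\mathcal V$ through its ring of multipliers
$$O=\{f\in F: f\mathcal V\subset\mathcal V\}.$$

**Lemma 3.1.1.** *The holomorphic elements of $O$ are constant, and $O$ has elements of every sufficiently large pole order.*

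Proof. If $f\in O$ were nonzero with $f(0)=0$, the elements $f^ka$ with $0\neq a\in\mathcal V$ and $k\gg0$ would make $\mathcal V\cap P$ infinite-dimensional.

For large $n$, every $bz^{-n}$ with $b\in\mathfrak g$ is the leading term of an element of $\mathcal V$. By Burnside's theorem, products of elements of $ad\,\mathfrak g$ span $\operatorname{End}\mathfrak g$. So for large $n$, every $Bz^{-n}$ with $B\in\operatorname{End}\mathfrak g$ is the leading term of an $F$-linear operator preserving $\mathcal V$. By [R] there is a multilinear noncommutative polynomial whose values on matrices of size $\dim\mathfrak g$ are scalar and not all zero. Evaluating it on these operators gives the required elements of $O$. ∎

An *order* in a Lie algebra over $\mathbb C((t))$ is a $\mathbb C[[t]]$-lattice closed under the bracket.

**Theorem 3.1.2** (Trichotomy). *Let $\mathcal V$ be a Fredholm Lagrangian subalgebra of $D$.*

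(a) *The fraction field of $O$ is the function field of a smooth projective curve $X$, on which $z$ is a local coordinate at a point $o$. The germ $dz$ extends to a rational differential $\omega$ without zeros. If $\Sigma$ is the set of poles of $\omega$, exactly one of the following holds:*

- *elliptic type: $X=\mathbb C/\Lambda$ with coordinate $z$, and $\Sigma=\emptyset$;*
- *trigonometric type: $X=\mathbb P^1$ with coordinate $u=e^{\kappa z}$, and $\Sigma=\{0,\infty\}$;*
- *rational type: $X=\mathbb P^1$ with coordinate $z$, and $\Sigma=\{\infty\}$.*

(b) *There is an algebraic Lie algebra bundle $\mathcal A$ on $X\setminus\Sigma$, with nondegenerate Killing form, whose holomorphic germs at $o$ are identified with $P$. There is also a subalgebra $W$ of the formal Laurent sections of $\mathcal A$ along $\Sigma$, Lagrangian for $\sum_{q\in\Sigma}\operatorname{Res}_q(\,,)\,\omega$ and contained in a product of orders. The algebra $\mathcal V$ consists of the sections of $\mathcal A$ over $X\setminus(\Sigma\cup\{o\})$ whose expansions lie in $W$.*

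Proof. Let $f\in O$ have pole order $n>0$. Leading terms show that $O$ and $\mathcal V$ are free over $\mathbb C[f]$, of ranks $n$ and $n\dim\mathfrak g$. So $\mathbb K=\operatorname{Frac}O$ has degree $n$ over $\mathbb C(f)$. Let $X$ be its smooth projective curve.

The order at $z=0$ is a valuation of $\mathbb K$ with value group $\mathbb Z$. It defines a point $o$ at which $z$ is a local coordinate, and $o$ is the only pole of $f$. The integral closure $R$ of $O$ is therefore the ring of regular functions on $X\setminus o$.

The Lie algebra $\mathbb K\mathcal V$ has dimension $\dim\mathfrak g$ over $\mathbb K$ and spans $D$ over $F$, so its Killing form is $(\,,)$. The subalgebra $M=R\mathcal V$ is a finitely generated $R$-module. Taking traces, we get $(M,M)\subset R$.

The span of $(\mathcal V,\mathcal V)$ is a nonzero $O$-submodule of $R$. Since the conductor of $O$ in $R$ is nonzero, this span contains a nonzero ideal $\Gamma(X\setminus o,\mathcal O(-\Delta))$ of $R$. The functional $\phi\mapsto\operatorname{Res}_0\phi\,dz$ on $F$ vanishes on this ideal, because $\mathcal V$ is isotropic. It also vanishes on holomorphic germs. So it descends to $H^1(X,\mathcal O(-\Delta))$. By Serre duality it equals $\operatorname{Res}_o\phi\,\omega$ for a rational differential $\omega$, and hence $\omega=dz$ near $o$.

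Let $M^\circ$ be the set of $a\in\mathbb K\mathcal V$ such that $(a,M)\,\omega$ is regular on $X\setminus o$. The residue theorem gives
$$M^\circ\subset\mathcal V^\perp=\mathcal V\subset M .$$
Let $q\ne o$, let $t$ be a local parameter at $q$, and put $k=\operatorname{ord}_q\omega$. If $M_q^\vee\supset M_q$ is the dual lattice for the Killing form, then
$$t^{-k}M_q\subset t^{-k}M_q^\vee=M_q^\circ\subset M_q .$$
Thus $k\le0$, and $M_q^\vee=M_q=M_q^\circ$ when $k=0$. The degree of $\omega$ is $2\,\mathrm{genus}(X)-2$, so (a) follows.

For (b), glue $M$ to the lattice $\mathbb K\mathcal V\cap P$ at $o$ to obtain $\mathcal A$. Let $W$ be the closure of $\mathcal V$ in the product $\widehat M$ of the completions of $M$ along $\Sigma$. The quotient $M/M^\circ$ is supported on $\Sigma$, so it equals $\widehat M/\widehat M^\perp$. By the residue theorem the two forms on this quotient differ by a sign. Since $\mathcal V/M^\circ$ is Lagrangian in it, (b) follows. ∎

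**Corollary 3.1.3.** *For an $r$-matrix with arbitrary base, the pair $(X,\omega)$ attached to $\mathcal V_\lambda$ is independent of $\lambda$. In particular $r$ has a well-defined type.*

Proof. Multiplication by $f\in F$ commutes with $\nabla$. Apply Proposition 2.2.1(c) to $b=fa$, with $a$ a section of $\mathcal V$. This shows that the ring of multipliers is locally constant in $\lambda$. ∎

### 3.2. Loop algebras.

We collect the facts needed to describe $\mathcal A$ and $W$. For those quoted without other reference, see [K, Ch. 8] and [Ku].

Each conjugacy class in $\operatorname{Out}\mathfrak g$ determines an affine Dynkin diagram $\Pi$ and a Coxeter automorphism $\sigma$, of order $m$ say. Let $\mathfrak g_j$ be the eigenspace of $\sigma$ with eigenvalue $e^{2\pi ij/m}$. Then $\mathfrak h=\mathfrak g_0$ is toral. The loop algebra
$$\mathfrak L=\bigoplus_{j\in\mathbb Z}\mathfrak g_j\,e^{jz/m}=\mathfrak n_-\oplus\mathfrak h\oplus\mathfrak n_+$$
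is graded by $j$ and is a module over $\mathbb C[u^{\pm1}]$, where $u=e^z$. It has generators $e_\alpha,f_\alpha$ ($\alpha\in\Pi$) of degrees $1,-1$, with $(e_\alpha,f_\alpha)=1$. The weight of $e_\alpha$ is $(h_\alpha,\cdot)$, where $h_\alpha=[e_\alpha,f_\alpha]$.

A root of weight $\mu$ and degree $j$ is regarded as the affine function $\mu+j/m$ on $\mathfrak h_{\mathbb R}$. It is real if $\mu\neq0$. Let $G_{\mathfrak L}$ be the group generated by the $\exp(ad\,e)$ for real root vectors $e$.

For $\Gamma\subsetneq\Pi$ the $h_\alpha$, $\alpha\in\Gamma$, are linearly independent, and the corresponding $e_\alpha,f_\alpha$ generate a semisimple subalgebra $\mathfrak s_\Gamma$. Put $\mathfrak m_\Gamma=\mathfrak h+\mathfrak s_\Gamma$ and $\mathfrak n^\pm_\Gamma=\mathfrak s_\Gamma\cap\mathfrak n_\pm$. Evaluation at $z=0$ embeds $\mathfrak m_\Gamma$ isometrically in $\mathfrak g$.

Let $\mathfrak L^+,\mathfrak L^-$ be the completions at $u=0,\infty$, each with the form given by the constant term of $(\,,)$. Their *parahoric* subalgebras are the $G_{\mathfrak L}$-conjugates of
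$$\mathfrak p^\pm_\Gamma=\mathfrak m_\Gamma+\overline{\mathfrak n_\pm}=\mathfrak m_\Gamma\oplus\mathfrak u_\Gamma^\pm,\qquad\mathfrak u^\pm_\Gamma=(\mathfrak p_\Gamma^\pm)^\perp .$$
The preimage in $\mathfrak p_\Gamma^\pm$ of a parabolic subalgebra of $\mathfrak m_\Gamma$ is parahoric. For $\mathsf x\in\mathfrak h_{\mathbb R}$, the closed span $\mathfrak p^\pm(\mathsf x)$ of $\mathfrak h$ and the root spaces with $\pm\beta(\mathsf x)\geq0$ is parahoric. It is some $\mathfrak p_\Gamma^\pm$ when $\mathsf x$ lies in the closed fundamental alcove.

**(L1)** An algebraic Lie algebra bundle with fibre $\mathfrak g$ is étale locally trivial, by rigidity of $\mathfrak g$. Over $\mathbb C^*$ its algebra of sections is isomorphic to one of the algebras $\mathfrak L$, and over $\mathbb C$ to $\mathfrak g[z]$ ([P]; see also [A]).

**(L2)** (Birkhoff decomposition.) Any pair of parahorics in $\mathfrak L^+,\mathfrak L^-$ is carried by one element of $G_{\mathfrak L}$ to a pair $\mathfrak p^+(\mathsf x_+),\mathfrak p^-(\mathsf x_-)$.

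**(L3)** Let $A$ be a semisimple automorphism of $\mathfrak g$ with eigenvalues of modulus one, and let $\mathfrak a$ be a Cartan subalgebra of $\mathfrak g^A$. Consider the functions $\mu+a$ on $\mathfrak a_{\mathbb R}$, where $\mu\neq0$ is a weight of $\mathfrak a$ on the $e^{2\pi ia}$-eigenspace of $A$. They form an affine root system. Each alcove has a unique point $\mathsf x$ at which its simple roots take equal values, and $A\exp(2\pi i\,ad\,\mathsf x)$ is a Coxeter automorphism with fixed algebra $\mathfrak a$.

**Lemma 3.2.1.** *Every order $\mathfrak o\subset\mathfrak L^\pm$ lies in a parahoric subalgebra.*

Proof. For $a\in\mathfrak o$ and $t\in\mathbb C$, the operator $\exp(t\,ad\,a)$ is defined on each finite-dimensional quotient $\mathfrak o/u^{\pm k}\mathfrak o$, and hence on $\mathfrak o$. These operators generate a bounded group of automorphisms of $\mathfrak L^\pm$. By the Bruhat–Tits fixed point theorem [BT], this group normalizes a parahoric $\mathfrak p$. Differentiating in $t$ gives $[\mathfrak o,\mathfrak p]\subset\mathfrak p$, and parahorics are self-normalizing. ∎

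## 4. The three families.

For each type we write down $r$-matrices and then characterize their vertex algebras. Every isomorphism of Lie algebra bundles used below acts near $z=0$ through an element of $\mathcal G$.

### 4.1. The trigonometric family.

A *triple* is a bijection $\tau:\Gamma_1\to\Gamma_2$ between proper subsets of $\Pi$ that preserves the products $(h_\alpha,h_\beta)$. No nilpotency condition is imposed.

Given constants $c_\alpha\neq0$, the rules $Te_\alpha=c_\alpha e_{\tau\alpha}$ and $Tf_\alpha=c_\alpha^{-1}f_{\tau\alpha}$ define an isometric isomorphism $T:\mathfrak s_{\Gamma_1}\to\mathfrak s_{\Gamma_2}$. We call these isomorphisms *graded*. They are exactly the isometric isomorphisms that preserve degrees. Extend $T$ to $\mathfrak n_+$ by zero on the other root spaces, and call $T$ *regular* if $1-T$ is invertible on $\mathfrak n^+_{\Gamma_2}$. This holds when the $c_\alpha$ are small.

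**Definition 4.1.1.** *A trigonometric datum consists of a triple $\tau$, a subspace $\mathfrak l\subset\mathfrak h$ and an element $s\in\Lambda^2\mathfrak h$ such that, for all $\alpha\in\Gamma_1$,*
$$h_\alpha-h_{\tau\alpha}\perp\mathfrak l,\qquad\eta_\alpha:=\tfrac12(h_\alpha+h_{\tau\alpha})+s(h_\alpha-h_{\tau\alpha})\in\mathfrak l .\tag{4.1.1}$$
*Here $s$ acts on $\mathfrak h$ by contraction in the second factor.*

Given a datum, let $T_\lambda$ be the graded isomorphism with $c_\alpha=e^{-\lambda(\eta_\alpha)}$, and put
$$\mathfrak v=\{(h+(s-\tfrac12)b,\ h+(s+\tfrac12)b):\ h\in\mathfrak l,\ b\in\mathfrak h,\ b\perp\mathfrak l\}.\tag{4.1.2}$$
On $\mathfrak h\oplus\mathfrak h$ and on $\mathfrak L^+\oplus\mathfrak L^-$ we use the difference of the forms on the two summands.

**Lemma 4.1.2.**

(a) *For a given triple, the spaces (4.1.2) are exactly the Lagrangian subspaces of $\mathfrak h\oplus\mathfrak h$ containing all $(h_\alpha,h_{\tau\alpha})$.*

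(b) *For a given datum, every graded isomorphism inducing $\tau$ is conjugate under $\exp(ad\,\mathfrak h)$ to some $T_\lambda$. In particular $T_\lambda$ is regular for generic $\lambda$.*

Proof. (a) For any $\mathfrak l$ and $s$, the space (4.1.2) is isotropic of dimension $\dim\mathfrak h$. Conversely, let $\mathfrak v$ be Lagrangian and put $\mathfrak l=\{h:(h,h)\in\mathfrak v\}$. For $(a,a')\in\mathfrak v$ the differences $a'-a$ fill $\mathfrak l^\perp$. The map $a'-a\mapsto\frac12(a+a')$ from $\mathfrak l^\perp$ to $\mathfrak h/\mathfrak l$ is skew, so it is induced by some $s$. The condition $(h_\alpha,h_{\tau\alpha})\in\mathfrak v$ is then (4.1.1).

(b) Conjugating $T_\lambda$ by $\exp(ad\,b)$ gives the constants $\exp(-\lambda(\eta_\alpha)-(h_\alpha-h_{\tau\alpha},b))$. The exponents are linearly independent functions of $(\lambda,b)$. Indeed, $\sum k_\alpha\eta_\alpha=0$ and $\sum k_\alpha(h_\alpha-h_{\tau\alpha})=0$ together imply $\sum k_\alpha h_\alpha=0$. ∎

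Let $\Omega_j$ be the component of $\Omega$ in $\mathfrak g_j\otimes\mathfrak g_{-j}$, and let $e_\beta,f_\beta$ be dual root bases of $\mathfrak n^\pm_{\Gamma_1}$. With $K_\lambda=(1-T_\lambda)^{-1}T_\lambda$ and $z=x-y$, set
$$r=\tfrac12\coth\tfrac z2\;\Omega_0+\sum_{j=1}^{m-1}\frac{e^{jz/m}}{e^z-1}\,\Omega_j+s+\sum_\beta\Big(f_\beta(x)\otimes(K_\lambda e_\beta)(y)-(K_\lambda e_\beta)(x)\otimes f_\beta(y)\Big).\tag{4.1.3}$$
Since $K_\lambda$ preserves degrees, this depends only on $\lambda$ and $x-y$.

For a graded $T$ inducing $\tau$, the space
$$W(T,\mathfrak v)=(\mathfrak u^+_{\Gamma_1}\oplus\mathfrak u^-_{\Gamma_2})+\operatorname{graph}T+\mathfrak v$$
is a Lagrangian subalgebra of $\mathfrak L^+\oplus\mathfrak L^-$. For any Lagrangian subalgebra $W$, let $\mathcal V(W)\subset D$ consist of the elements of $\mathfrak L[(1-u)^{-1}]$ whose expansions lie in $W$. It is an isotropic subalgebra by the residue theorem, and $\mathcal V(W)\cap P=W\cap\mathfrak L$.

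**Proposition 4.1.3.** *Wherever $T_\lambda$ is regular, (4.1.3) is an $r$-matrix with base $\mathfrak l$ and vertex algebra $\mathcal V(W(T_\lambda,\mathfrak v))$.*

Proof. The pole, skew-symmetry and $\mathfrak l$-invariance can be read off from the formula. Write $W_\lambda=W(T_\lambda,\mathfrak v)$. Choose $\tilde v\in\mathfrak h$, linear in $v$, with $(\tilde v,h)=v(h)$ on $\mathfrak l$. We apply Lemma 2.3.4 with $\mathcal W_\lambda=\mathcal V(W_\lambda)$ and
$$n(v)=\pi_\lambda(\tilde v/z)=\tfrac12\coth\tfrac z2\;\tilde v+s\tilde v .$$
Condition (i) is clear.

As a function of $x$, the pair of expansions of $r$ at $e^x=0,\infty$ is $\sum_b\mathsf R(b)\otimes b^*(y)$. Here $b,b^*$ run over dual homogeneous bases of $\mathfrak L$, and
$$\mathsf R(b)=\begin{cases}-\big((1+K)b,\ Kb\big),&b\in\mathfrak n_+,\\ \big((s-\frac12)b,\ (s+\frac12)b\big),&b\in\mathfrak h,\\ \big(K^*b,\ (1+K^*)b\big),&b\in\mathfrak n_-.\end{cases}$$
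We have $K=T(1+K)$. The adjoint $T^*$ equals $T^{-1}$ on $\mathfrak n^-_{\Gamma_2}$ and vanishes on the other negative root spaces. So $\mathsf R(b)\in W_\lambda$ for $b\in\mathfrak n_\pm$, and also for $b\in\mathfrak h\cap\mathfrak l^\perp$.

The expansions of $n(v)$ agree with $\mathsf R(\tilde v)$ modulo $\mathfrak u^+_{\Gamma_1}\oplus\mathfrak u^-_{\Gamma_2}$. Hence $r-\sum n(v_i)\otimes h_i$ has expansions in $W_\lambda\otimes\mathfrak g$. This gives $C_\lambda\cap\ker\iota^*\subset\mathcal W_\lambda$, and clearly $\mathfrak l\subset\mathcal W_\lambda$.

Finally, the definition of $\eta_\alpha$ gives $W_{\lambda+v}=\exp(-ad\,\mathsf R(\tilde v))W_\lambda$. Differentiating proves the rest of (ii). ∎

We turn to the converse. The next lemma adapts the description of Lagrangian subalgebras of reductive Lie algebras due to Karolinsky and Delorme [D].

**Lemma 4.1.4.** *Let $W\subset\mathfrak L^+\oplus\mathfrak L^-$ be a Lagrangian subalgebra contained in a product of orders. There are parahorics $\mathfrak p^\pm$, with reductive quotients $\mathfrak m^\pm=\mathfrak s^\pm\oplus\mathfrak z^\pm$, such that $W$ is the preimage of $\operatorname{graph}T\oplus\mathfrak v_0$. Here $T:\mathfrak s^+\to\mathfrak s^-$ is an isometric isomorphism of the semisimple parts, and $\mathfrak v_0$ is Lagrangian in the sum $\mathfrak z^+\oplus\mathfrak z^-$ of the centres.*

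Proof. By Lemma 3.2.1 we can choose minimal parahorics $\mathfrak p^\pm$ containing the two projections of $W$. Then $W$ contains $(\mathfrak p^+\oplus\mathfrak p^-)^\perp$, so it is the preimage of a Lagrangian subalgebra $\overline W\subset\mathfrak m^+\oplus\mathfrak m^-$.

Let $\mathfrak a$ be the projection of $\overline W$ to $\mathfrak m^+$. It lies in no proper parabolic subalgebra. The ideal $[\mathfrak a,\operatorname{rad}\mathfrak a]$ consists of nilpotent elements, so it vanishes by Morozov's theorem [B, §10]. The centralizer of a noncentral element of $\mathfrak m^+$ lies in a proper parabolic. Hence $\mathfrak a$ is the sum of a semisimple algebra $\mathfrak a'\subset\mathfrak s^+$ and a subspace of $\mathfrak z^+$.

The form is nondegenerate on $\mathfrak a'$, being the trace form of a faithful representation. Since $\mathfrak a^\perp=\overline W\cap\mathfrak m^+\subset\mathfrak a$, we get $\mathfrak a'=\mathfrak s^+$ and $\overline W\cap\mathfrak m^+\subset\mathfrak z^+$. The same holds in $\mathfrak m^-$. Therefore $[\overline W,\overline W]$ is the graph of an isomorphism $T$, which is isometric by isotropy. To finish, note that $\overline W\subset(\operatorname{graph}T)^\perp=\operatorname{graph}T\oplus\mathfrak z^+\oplus\mathfrak z^-$. ∎

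**Proposition 4.1.5.** *Let $\mathcal V$ be of trigonometric type with $\kappa=1$, and suppose that $\mathcal V\cap P$ has no nonzero nilpotent element. Then $\mathcal V$ is $\mathcal G$-conjugate to a vertex algebra of an $r$-matrix (4.1.3).*

Proof. By Theorem 3.1.2 and (L1) we may take $\mathcal V=\mathcal V(W)$, with $W$ as in Lemma 4.1.4. By hypothesis $W\cap\mathfrak L$ has no nonzero nilpotent element.

*Step 1: the parahorics.* By (L2) we may assume $\mathfrak p^\pm=\mathfrak p^\pm(\mathsf x_\pm)$. A real root with $\beta(\mathsf x_+)>0>\beta(\mathsf x_-)$ would have its root vector in $(\mathfrak p^+\oplus\mathfrak p^-)^\perp\subset W$. So no wall strictly separates $\mathsf x_+$ from $\mathsf x_-$, and the two points lie in one closed alcove. Using the affine Weyl group we may assume $\mathfrak p^+=\mathfrak p^+_{\Gamma_1}$ and $\mathfrak p^-=\mathfrak p^-_{\Gamma_2}$.

*Step 2: the stabilizer of $T$.* The algebra
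$$\mathfrak q=\mathfrak L\cap\mathfrak p^+\cap\mathfrak p^-=\mathfrak n^-_{\Gamma_1}\oplus\mathfrak h\oplus\mathfrak n^+_{\Gamma_2}$$
integrates to a connected algebraic group $Q_0$ of $\mathbb C[u^{\pm1}]$-linear automorphisms of $\mathfrak L$. Let $d$ be the degree derivation and put $Q=Q_0\exp(\mathbb Cd)$. This group acts on $\mathfrak m^\pm$, and hence on the connected component $Y$ of $T$ in the smooth affine variety of isomorphisms $\mathfrak s_{\Gamma_1}\to\mathfrak s_{\Gamma_2}$. All points of $Y$ are isometric.

Let $a\in\operatorname{Lie}Q$ be nilpotent and fix $T$. Since $Q/[Q,Q]$ is a torus, $a$ lies in $\mathfrak q$ and its images $a^\pm\in\mathfrak m^\pm$ lie in $\mathfrak s^\pm$. That $a$ fixes $T$ means $a^-=Ta^+$. So $a\in W\cap\mathfrak L$, and $a=0$. The identity component $Q_T$ of the stabilizer of $T$ is therefore a torus.

*Step 3: conjugates of graded isomorphisms are dense in $Y$.* The component $Y$ contains all the graded isomorphisms of some triple. Take one, $T'$, with small constants $c_\alpha$. Identify the tangent space at $T'$ with $\mathfrak s_{\Gamma_2}$, so that $a\in\mathfrak q$ moves $T'$ in the direction $a^--T'a^+$.

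For $a\in\mathfrak n^+_{\Gamma_2}$ this direction lies in $\mathfrak n^+_{\Gamma_2}$ and is close to $a$. For $a=T'^{-1}b$ with $b\in\mathfrak n^-_{\Gamma_2}$, it lies in $\mathfrak n^-_{\Gamma_2}$ and is close to $-b$. Varying the $c_\alpha$ supplies the Cartan directions. So the action map from $Q\times\{\text{graded isomorphisms}\}$ to the irreducible variety $Y$ is dominant.

*Step 4: $T$ is conjugate to a graded isomorphism.* Since $Q_T$ is a torus, there is a smooth $Q_T$-stable subvariety $Y'$ through $T$ whose tangent space is complementary to that of the orbit. At points of $Y'$ near $T$, a fixed complement of $\operatorname{Lie}Q_T$ in $\operatorname{Lie}Q$ still injects into the normal space of $Y'$. The stabilizer algebras of these points therefore lie in $\operatorname{Lie}Q_T$.

By Step 3, one of these points is fixed by a $Q$-conjugate of $d$. That conjugate then fixes $T$ as well. Thus a $Q$-conjugate of $T$ is graded, and hence so is a $Q_0$-conjugate.

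*Step 5.* By Lemma 4.1.2 we may now assume $W=W(T_\lambda,\mathfrak v)$ for some datum and some $\lambda$. If $T_\lambda b=b$ with $b\in\mathfrak n_{\Gamma_2}^+$, then $b$ is a nilpotent element of $W\cap\mathfrak L$. So $T_\lambda$ is regular, and Proposition 4.1.3 applies. ∎

### 4.2. The elliptic family.

Let $\Lambda=2\pi i\mathbb Z+\varpi\mathbb Z$ with $\operatorname{Re}\varpi<0$, and put $q=e^\varpi$. The odd function
$$\vartheta(z)=(e^{z/2}-e^{-z/2})\prod_{k\geq1}\frac{(1-q^ke^z)(1-q^ke^{-z})}{(1-q^k)^2}$$
satisfies $\vartheta'(0)=1$, $\vartheta(z+2\pi i)=-\vartheta(z)$ and $\vartheta(z+\varpi)=-e^{-z-\varpi/2}\vartheta(z)$.

An *elliptic datum* consists of $\varpi$, a Coxeter automorphism $\sigma$, and an automorphism $T$ of $\mathfrak g$ of finite order commuting with $\sigma$. Such a $T$ permutes the lines $\mathbb Ce_\alpha$, so it plays the role of a triple with $\Gamma_1=\Gamma_2=\Pi$. Put $\mathfrak l=\mathfrak h^T$ and identify $\mathfrak l^*$ with $\mathfrak l$ by the Killing form.

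Decompose $\mathfrak g=\mathfrak l\oplus\bigoplus_\chi\mathfrak g_\chi$ into joint eigenspaces of $\sigma$, $T$ and $ad\,\mathfrak l$. On $\mathfrak g_\chi$ these act by $e^{2\pi ij_\chi/m}$, $e^{2\pi it_\chi}$ and $\mu_\chi$. Write $\Omega=\Omega_{\mathfrak l}+\sum\Omega_\chi$ with $\Omega_\chi\in\mathfrak g_\chi\otimes\mathfrak g_{-\chi}$, and set
$$r=\frac{\vartheta'(z)}{\vartheta(z)}\,\Omega_{\mathfrak l}+\sum_\chi e^{j_\chi z/m}\,\frac{\vartheta(w_\chi-z)}{\vartheta(w_\chi)\vartheta(z)}\,\Omega_\chi,\qquad w_\chi=\mu_\chi(\lambda)+2\pi it_\chi-\frac{j_\chi\varpi}m ,\tag{4.2.1}$$
where $z=x-y$. Since the $t_\chi$ are real, no $w_\chi$ lies in $\Lambda$ for generic $\lambda$.

Let $\mathcal W_\lambda$ be the Lie algebra of meromorphic functions $a:\mathbb C\to\mathfrak g$ with poles only in $\Lambda$ and
$$a(z+2\pi i)=\sigma a(z),\qquad a(z+\varpi)=Te^{ad\,\lambda}a(z).\tag{4.2.2}$$
Fourier expansion shows that $\mathcal W_\lambda\cap P=\mathfrak l$ exactly when no $w_\chi$ lies in $\Lambda$.

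**Proposition 4.2.1.** *Wherever no $w_\chi$ lies in $\Lambda$, (4.2.1) is an $r$-matrix with base $\mathfrak l$ and vertex algebra $\mathcal W_\lambda$.*

Proof. The pole, skew-symmetry and invariance are clear, and $\mathcal W_\lambda$ is isotropic by the residue theorem. The space $C_\lambda$ is spanned by $\frac{\vartheta'}\vartheta\mathfrak l$, by $\mathfrak g_\chi$ times the coefficient of $\Omega_\chi$, and by the $z$-derivatives of these functions. All of them lie in $\ker\iota^*$ and satisfy (4.2.2), except for $n(v)=\frac{\vartheta'}\vartheta v$. This function is $2\pi i$-periodic and satisfies $n(v)(z+\varpi)=n(v)(z)-v$. Hence $\partial_v+ad\,n(v)$ preserves (4.2.2), and Lemma 2.3.4 applies. ∎

We use the following form of Atiyah's theorem [At]. Semistable bundles of degree $0$ on $\mathbb C/\Lambda$ are tensor equivalent to vector spaces with commuting operators $A,B,N$, where $A,B$ are semisimple with eigenvalues of modulus one and $N$ is nilpotent. The sections of the bundle satisfy $a(z+2\pi i)=Aa(z)$ and $a(z+\varpi)=Be^Na(z)$. Its global holomorphic sections are constant.

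**Lemma 4.2.2.** *Let $\mathcal V$ be of elliptic type, with bundle $\mathcal A$. If $\mathcal A$ is not semistable, then $\mathcal V\cap P=H^0(\mathcal A)$ is nonabelian and contains a nonzero nilpotent element.*

Proof. The bundle $\mathcal A$ is self-dual, so it has degree $0$. Let $0\neq\mathcal A_{>0}\subset\mathcal A_{\geq0}$ be the indicated steps of its Harder–Narasimhan filtration. Slopes add under tensor products. So $\mathcal A_{\ge0}$ is a bundle of subalgebras, and its orthogonal $\mathcal A_{>0}$ is a bundle of ideals of nilpotent elements. By [B, §10], the fibres of $\mathcal A_{\geq0}$ are parabolic, with nilradicals $\mathcal A_{>0}$. Positivity of the slopes gives $H^0(\mathcal A_{>0})\neq0$ and $H^1(\mathcal A_{>0})=0$.

The character $a\mapsto\operatorname{tr}(ad\,a|\mathcal A_{>0})$ is dual to a section of $\mathcal A_{\geq0}/\mathcal A_{>0}$. This section lifts to a section $b$ of $\mathcal A_{\ge0}$. On each nilradical $ad\,b$ has positive eigenvalues, so $b$ does not commute with $H^0(\mathcal A_{>0})$. ∎

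**Proposition 4.2.3.** *Let $\mathcal V$ be of elliptic type with lattice $\Lambda$ as above, and suppose that $\mathcal V\cap P$ has no nonzero nilpotent element. Then $\mathcal V$ is $\mathcal G$-conjugate to a vertex algebra of an $r$-matrix (4.2.1).*

Proof. By Lemma 4.2.2, $\mathcal A$ is semistable. So it is given by $\mathfrak g$ with commuting automorphisms $A,B$ and a nilpotent derivation $N=ad\,e$ commuting with them. The element $e$ is a nilpotent global section, so $e=0$. Thus $\mathfrak l=H^0(\mathcal A)$ is the fixed algebra of $A$ and $B$. It is reductive in $\mathfrak g$ and has no nonzero nilpotent element, so it is toral.

Let $\mathfrak a$ be the centralizer of $\mathfrak l$ in $\mathfrak g^A$. It is reductive and $B$-stable, and its $B$-fixed part $\mathfrak l$ is central. A semisimple automorphism of a nonzero semisimple Lie algebra has nonzero fixed vectors, so $[\mathfrak a,\mathfrak a]=0$. Hence $\mathfrak a$ is a Cartan subalgebra of $\mathfrak g^A$.

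The automorphism $B$ acts linearly on $\mathfrak a_{\mathbb R}$, with fixed space $\mathfrak l_{\mathbb R}$, and it permutes the affine roots of (L3). A root vanishing on $\mathfrak l_{\mathbb R}$ would have its root vector in $\mathfrak a$, which is impossible. So $\mathfrak l_{\mathbb R}$ meets an open alcove. This alcove is $B$-stable, and therefore its distinguished point $\mathsf x$ lies in $\mathfrak l$.

Conjugation by $e^{z\,ad\,\mathsf x}$ replaces $A$ by a Coxeter automorphism $\sigma$ with $\mathfrak h=\mathfrak a$, and replaces $B$ by $B'=Be^{\varpi\,ad\,\mathsf x}$. The centralizer of $\sigma$ is an extension of a finite group by the torus $\exp(ad\,\mathfrak h)$. Hence $B'=Te^{ad\,\lambda}$, with $T$ of finite order commuting with $\sigma$ and $\lambda\in\mathfrak h$. We have $\mathfrak h^T=\mathfrak l$ and $\mathfrak h=\mathfrak l\oplus(1-T)\mathfrak h$, so after conjugating by $\exp(ad\,\mathfrak h)$ we may assume $\lambda\in\mathfrak l$. Now $\mathcal V=\mathcal W_\lambda$ and $\mathcal W_\lambda\cap P=\mathfrak l$, so Proposition 4.2.1 applies. ∎

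### 4.3. The rational family.

Here $\mathfrak h$ is a Cartan subalgebra of $\mathfrak g$, and $\alpha$ runs over the roots and $0$. For $\mathsf x\in\mathfrak h_{\mathbb R}$, consider the parahoric $\mathfrak p\subset\mathfrak g((z^{-1}))$ and its orthogonal for the residue form:
$$\mathfrak p=\prod_{k\leq\alpha(\mathsf x)}\mathfrak g_\alpha z^k,\qquad\mathfrak p^\perp=\prod_{k<\alpha(\mathsf x)-1}\mathfrak g_\alpha z^k .$$
Let $\mathsf x$ be a vertex of the fundamental alcove, so that $|\alpha(\mathsf x)|\le1$ for all $\alpha$. The finite-dimensional Lie algebra $\mathfrak d=\mathfrak p/\mathfrak p^\perp$ is then the direct sum of two Lagrangian subalgebras. One is $\mathfrak q=\mathfrak p\cap\mathfrak g[z]$, and the other is the image $\mathfrak q'$ of $z^{-1}\mathfrak g[[z^{-1}]]$.

A *rational datum* consists of such a vertex and a Lagrangian subalgebra $\mathfrak w\subset\mathfrak d$ for which $\mathfrak l=\mathfrak w\cap\mathfrak q$ lies in $\mathfrak h$. With $\tilde v\in\mathfrak h$ as before, put $n(v)=\tilde v/z$ and $\mathfrak w_\lambda=\exp(-ad\,n(\lambda))\mathfrak w$. The exponential is polynomial in $\lambda$.

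On the Zariski neighbourhood of $0$ where $\mathfrak w_\lambda\cap\mathfrak q=\mathfrak l$, the space
$$n(\mathfrak l^*)\oplus\big(\mathfrak w_\lambda\cap n(\mathfrak l^*)^\perp\big)$$
is a Lagrangian complement of $\mathfrak q$. So it is the graph of the map $\mathfrak q'\to\mathfrak q$ given by contracting a tensor $\rho(\lambda)\in\Lambda^2\mathfrak q$ in the second factor. Set
$$r=\frac\Omega{x-y}+\rho(\lambda;x,y).\tag{4.3.1}$$
The function $\rho$ is rational in $\lambda$ and has degree at most one in each of $x$ and $y$.

**Proposition 4.3.1.**

(a) *Formula (4.3.1) defines an $r$-matrix with base $\mathfrak l$. Its vertex algebra consists of the Laurent polynomials in $\mathfrak p$ with image in $\mathfrak w_\lambda$.*

(b) *Let $\mathcal V$ be of rational type, with $\mathcal V\cap P$ a toral subalgebra of $\mathfrak g$. Then $\mathcal V$ is $\mathcal G$-conjugate to the vertex algebra at $0$ of an $r$-matrix (4.3.1).*

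Proof. (a) The space $C_\lambda$ consists of the Laurent polynomials in $\mathfrak p$ whose image lies in the graph of $\rho(\lambda)$. Let $\mathcal W_\lambda$ be the algebra described in the statement. It is isotropic and contains $\mathfrak l$ and $C_\lambda\cap\ker\iota^*$. By the definition of $\mathfrak w_\lambda$, its sections are preserved by $\partial_v+ad\,n(v)$. Now apply Lemma 2.3.4.

(b) By Theorem 3.1.2, (L1) and Lemma 3.2.1, we may assume that $\mathcal V=\mathfrak g[z^{\pm1}]\cap W$, where $\mathfrak p^\perp\subset W\subset\mathfrak p$ for a maximal parahoric $\mathfrak p$. By the Birkhoff decomposition, an inner automorphism of $\mathfrak g[z]$ brings $\mathfrak p$ to the form above, with $\mathsf x$ a dominant vertex of the affine Coxeter complex.

If $\alpha(\mathsf x)>1$, then $\mathfrak g_\alpha\subset\mathfrak p^\perp$ would give nilpotent elements of $\mathcal V\cap P$. So $\mathsf x$ lies in the closed fundamental alcove. Put $\mathfrak w=W/\mathfrak p^\perp$. Then $\mathfrak w\cap\mathfrak q=\mathcal V\cap P$ is abelian and consists of semisimple elements. The algebra $\mathfrak q$ integrates to an algebraic group of automorphisms of $\mathfrak g[z]$ that preserves $\mathfrak p$ and has maximal torus $\exp(ad\,\mathfrak h)$. An element of this group moves $\mathfrak w\cap\mathfrak q$ into $\mathfrak h$. ∎

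**Remark 4.3.2.** For $\mathfrak l=0$ these are Stolin's data [St]. They include all constant skew solutions of the classical Yang–Baxter equation, and so all quasi-Frobenius subalgebras of $\mathfrak g$. A combinatorial list is therefore not to be expected in the rational case.

## 5. Classification.

### 5.1. The problem of Etingof and Varchenko.

The results of Sections 2 to 4 combine as follows.

**Theorem 5.1.1** (Classification). *Let $r$ be an $r$-matrix with toral base, and let $\lambda_0$ be any point of its domain. After an automorphism of $\mathfrak g$, a dilation and a translation of $\lambda$, the germ of $r$ at $\lambda_0$ is gauge equivalent to a germ of*

- *the elliptic $r$-matrix (4.2.1) of a datum $(\varpi,\sigma,T)$, or*
- *the trigonometric $r$-matrix (4.1.3) of a datum $(\tau,\mathfrak l,s)$, or*
- *the rational $r$-matrix (4.3.1) of a datum $(\mathsf x,\mathfrak w)$.*

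*The three cases exclude each other. Conversely, every datum defines an $r$-matrix, and each of its germs is gauge equivalent to a function of $\lambda$ and $x-y$.*

Proof. Let $\mathfrak l$ be the base of $r$. The algebra $\mathcal V_{\lambda_0}$ is Fredholm and Lagrangian, with $\mathcal V_{\lambda_0}\cap P=\mathfrak l$. Apply Theorem 3.1.2, and use a dilation to normalize $\kappa$ or $\Lambda$. By Proposition 4.1.5, 4.2.3 or 4.3.1(b), some $g\in\mathcal G$ carries $\mathcal V_{\lambda_0}$ to the vertex algebra of a listed $r$-matrix at a point $\lambda_1$.

Let $\mathfrak l'$ be the base of that $r$-matrix. Intersecting with $P$ gives $g\mathfrak l=\mathfrak l'$, so $g(z)h$ is constant for each $h\in\mathfrak l$. Thus $g(z)g(0)^{-1}$ fixes $\mathfrak l'$ pointwise. Apply the automorphism $g(0)$ to $r$, translate $\lambda_0$ to $\lambda_1$, and use Theorem 2.3.2.

None of these operations changes the type, so the cases are exclusive. The converse follows from Propositions 4.1.3, 4.2.1, 4.3.1(a) and 2.3.3. ∎

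Different data can give equivalent germs. Theorem 2.3.2 is the criterion for this.

**Examples 5.1.2.**

(a) For $\mathfrak{sl}_2$ the diagram $\Pi$ has two vertices. Its trivial symmetry gives Felder's elliptic solution, and the nontrivial one gives Baxter's, with $\mathfrak l=0$. The empty triple gives the six-vertex solution. The identity on one vertex gives the dynamical trigonometric solution. The map from one vertex to the other forces $\mathfrak l=0$ and gives the seven-vertex solution.

(b) The algebras $G_2$, $F_4$ and $E_8$ each have a single affine diagram, and it has no symmetry. For them, an elliptic $r$-matrix with toral base must have a full Cartan subalgebra as base, and it is equivalent to Felder's.

### 5.2. Arbitrary bases.

Let $\mathfrak l$ now be any subalgebra. We first describe how to pass to a toral base when the stabilizer is toral. For reductive $\mathfrak l$ this construction appears in [EV, FGP].

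Suppose that $\mathfrak t=\mathfrak l_{\lambda_0}$ is toral. Choose a $\mathfrak t$-stable complement $\mathfrak k$ of $\mathfrak t$ in $\mathfrak l$, with basis $(b_p)$. Identify the slice $S=\lambda_0+\mathfrak k^\perp$ with $\mathfrak t^*$ by restriction. The points of $S$ are fixed by $\mathfrak t$, and the matrix $B_{pq}(\lambda)=\lambda([b_p,b_q])$ is invertible near $\lambda_0$.

**Proposition 5.2.1.** *The formula*
$$r'=r|_S+\sum_{p,q}(B^{-1})_{pq}\,b_p\otimes b_q$$
*is a bijection between germs at $\lambda_0$ of $r$-matrices $r$ with base $\mathfrak l$ and of $r$-matrices $r'$ with base $\mathfrak t$. It preserves the vertex algebras along $S$. We say that $r$ is induced from $r'$.*

Proof. The coadjoint action identifies $\exp(\mathfrak k)\times S$ with $\mathfrak l^*$ near $\lambda_0$. So $\mathfrak l$-equivariant germs correspond to $\mathfrak t$-invariant germs on $S$, and it remains to compare the equations (2.1.1).

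For $\lambda\in S$, let $E^S_\lambda\subset E_\lambda$ consist of the vectors with anchor in $\mathfrak k^\perp$. It is spanned by the $k_h$ with $h\in\mathfrak t$ and the vectors $\hat c+k_{h(c)}$, where $h(c)=\sum(B^{-1})_{pq}\langle b_q,c\rangle b_p$. Projecting the $\mathfrak l$-component onto $\mathfrak t$ identifies $E^S$ with the bundle $E'$ of $r'$. This preserves vertex algebras. It also preserves $\Upsilon$, because all anchors involved annihilate $\mathfrak k$.

The space $E_\lambda$ is spanned by $E^S_\lambda$ and the $k_h$, and the latter lie in the kernel of $\Upsilon$. So $r'$ satisfies (2.1.1) if and only if $r$ does along $S$. By equivariance, $r$ then does so near $\lambda_0$. ∎

**Proposition 5.2.2.** *If $r$ is elliptic or trigonometric, then $\mathfrak l_\lambda$ is toral for all $\lambda\in U$ outside a proper algebraic subset of $\mathfrak l^*$.*

Proof. Let $Z\subset\mathfrak l^*$ be the set of $\lambda$ for which $\mathfrak l_\lambda$ contains a nonzero nilpotent element of $\mathfrak g$. It is Zariski closed, because the projectivized nilpotent cone is complete. For $\lambda\in U\setminus Z$, Propositions 4.1.5 and 4.2.3 show that $\mathfrak l_\lambda=\mathcal V_\lambda\cap P$ is toral. We must prove that $Z\neq\mathfrak l^*$.

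*The trigonometric case.* After a dilation and a conjugation, write $\mathcal V_{\lambda_0}=\mathcal V(W)$. The group $G_{\mathfrak L}$ moves every parahoric to a standard one and induces all inner automorphisms of each $\mathfrak s_\Gamma$. So by Lemma 4.1.4 there are $\gamma^\pm\in G_{\mathfrak L}$ with $(\gamma^+,\gamma^-)W=W(T,\mathfrak v)$, where $T$ is graded and regular.

Write $\gamma^\pm=\prod_j\exp(ad\,e_j^\pm)$ with real root vectors $e^\pm_j$. Choose a polynomial $f$ in $(1-u)^{-1}$ with $f=1+O(u^N)$ at $0$ and $f=O(u^{-N})$ at $\infty$. Put
$$\gamma(t)=\prod_j\exp(tf\,ad\,e^+_j)\ \prod_j\exp\big(t(1-f)\,ad\,e_j^-\big).$$
Since $W$ lies between two lattices, $\gamma(1)\mathcal V(W)=\mathcal V(W(T,\mathfrak v))$ for large $N$. By Lemma 4.1.2 and Proposition 4.1.3, this algebra meets $P$ in a toral subalgebra.

The spaces $\mathcal V(W)\cap\gamma(t)^{-1}P$ all lie in one finite-dimensional space, and $\gamma(t)$ is polynomial in $t$. So the set of $t$ for which they contain a nonzero nilpotent element is Zariski closed. It omits $t=1$, so it is finite. Corollary 2.2.3, applied to a small $t$ outside this set, gives a point $\lambda\notin Z$.

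*The elliptic case.* Suppose that $Z=\mathfrak l^*$. There are finitely many nilpotent orbits. So on some open subset of $U$ there is a holomorphic function $e(\lambda)\in\mathfrak l_\lambda$ with values in a single nonzero nilpotent orbit. Generic coadjoint stabilizers are abelian [DV], so we may fix $\lambda$ in this subset with $\mathfrak l_\lambda$ abelian.

By Lemma 4.2.2 the bundle $\mathcal A$ of $\mathcal V_\lambda$ is semistable. Its section $e$ is constant in Atiyah's description, so $ad\,e$ has constant rank. By the Jacobson–Morozov theorem, $e$ is a section of the image of $ad\,e$. Since $X\setminus o$ is affine, $e=[e,a]$ for some $a\in\mathcal V_\lambda$.

Let $v\in\mathfrak l^*$ and choose $c\in C_\lambda$ with $\iota^*c=v$. As $e(\lambda)$ stays in one orbit, $\partial_ve=[p,e]$ for some $p\in\mathfrak g$. Proposition 2.2.1(b) gives $[c+p,e]\in\mathcal V_\lambda$. Therefore
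$$v(e)=\langle c+p,e\rangle=\langle c+p,[e,a]\rangle=\langle[c+p,e],a\rangle=0 .$$
Since $v$ is arbitrary, $e=0$, a contradiction. ∎

**Theorem 5.2.3.** *Let $\mathfrak l$ be any subalgebra of $\mathfrak g$.*

(a) *Near a generic point, every elliptic or trigonometric $r$-matrix with base $\mathfrak l$ is induced from one with toral base. The latter is equivalent, in the sense of Theorem 5.1.1, to (4.2.1) or (4.1.3).*

(b) *The base $\mathfrak l$ carries a non-rational $r$-matrix if and only if its generic coadjoint stabilizer is toral.*

(c) *If this condition holds, for instance if $\mathfrak l$ is reductive in $\mathfrak g$, then every $r$-matrix with base $\mathfrak l$ is generically induced from one described by Theorem 5.1.1.*

Proof. Parts (a) and (c), and the necessity in (b), follow from Propositions 5.2.1 and 5.2.2 and Theorem 5.1.1. For the sufficiency in (b), take $\Pi$ untwisted, with $\mathfrak h$ containing a toral stabilizer $\mathfrak t$. Induce from (4.1.3) with the empty triple, $s=0$ and base $\mathfrak t$. ∎

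## Appendix.

### A1. Proof of Lemma 2.1.2.

We have $\partial_vk_h=(ad^*_hv,0,0)$, and $\langle\partial_v\hat c,k_h\rangle=0$ for every section $c$ of $C$. Hence
$$\begin{aligned}\Upsilon(k_h,k_{h'},k_{h''})&=-\sum_{\rm cyc}\lambda([h,[h',h'']])=0,\\ \Upsilon(k_h,k_{h'},\hat c)&=\langle[h,h'],c\rangle-(\iota^*c)([h,h'])=0,\\ \Upsilon(k_h,\hat c,\hat c')&=\langle\partial_{ad^*_h\lambda}c+[h,c],\,c'\rangle .\end{aligned}$$
By condition (b), the operator $\partial_{ad^*_h\lambda}+ad\,h$ commutes with $\pi_\lambda$. So the last expression vanishes too.

Now take $c_j=\pi_\lambda a_j$ with $a_j\in D$ constant. Since $\partial_vc_j\in P$, skew-symmetry gives
$$\langle\partial_v\hat c_2,\hat c_3\rangle=-\langle\partial_vr,\,c_2\otimes c_3\rangle .$$
Thus the cyclic sum in $\Upsilon(\hat c_1,\hat c_2,\hat c_3)$ is minus the pairing of the right side of (2.1.1) with $c_1\otimes c_2\otimes c_3$.

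The left side of (2.1.1) is cyclically symmetric. Its residue along $x_1=x_2$ is $[\Omega^{12},r^{13}+r^{23}]=0$, so it is holomorphic. Pair it with $c_1\otimes c_2\otimes c_3$, taking residues in the order $x_3,x_2,x_1$. The term $[r^{12},r^{13}]$ gives $\langle[c_2,c_3],c_1\rangle$. The other two terms give pairings of $c_1$ with elements of $C_\lambda$, which vanish.

So $\Upsilon(\hat c_1,\hat c_2,\hat c_3)$ is the pairing of $c_1\otimes c_2\otimes c_3$ with the difference of the two sides of (2.1.1). These pairings are the Taylor coefficients of that difference. ∎

### A2. Proof of Lemma 2.3.1.

The pole and conditions (a) and (b) are clearly preserved. The map
$$\Phi(v,h,a)=(v,\ h-\theta^*ga,\ ga-\theta(v))$$
is an isometry. It fixes each $k_h$, and by (2.3.1) it carries $E$ to the bundle of $r^g$. This gives the assertion about vertex algebras. It remains to show that $\Phi$ preserves $\Upsilon$.

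For sections $e_j$ with anchors $w_j$, put $b_j=ga_j$, $\zeta_j=\theta(w_j)$ and $\zeta_{jk}=(\partial_{w_j}\theta)(w_k)$. Since $P$ is an isotropic subalgebra,
$$\langle[b_1-\zeta_1,b_2-\zeta_2],b_3-\zeta_3\rangle=\langle[a_1,a_2],a_3\rangle-\sum_{\rm cyc}\langle[\zeta_1,b_2]-[\zeta_1,\zeta_2],\,b_3\rangle ,$$
and
$$\langle(\partial_{w_1}\Phi)e_2,\Phi e_3\rangle=\langle[\zeta_1,b_2],b_3\rangle-\langle\zeta_{12},b_3\rangle+\langle\zeta_{13},b_2\rangle .$$
The Maurer–Cartan equation reads $\zeta_{12}-\zeta_{21}=[\zeta_1,\zeta_2]$. So the cyclic sum of the second line cancels the extra terms in the first. ∎

### A3. Proof of Proposition 2.3.3.

Let $\psi(\lambda,z)\in\mathfrak g$ be the image of $r_0(\lambda;z,z)$ under the Lie bracket. It commutes with $\mathfrak l$. In (2.1.1), let $x_1,x_2\to x$, put $x_3=y$, and apply the bracket to the first two factors. The Casimir operator acts on $\mathfrak g$ as the identity, so we obtain
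$$-\partial_xr+[\psi(x)\otimes1,r]+I=2J+\sum_i\partial_i\psi(x)\otimes h_i .$$
Here, writing $r=\sum a_k\otimes b_k$,
$$I=\sum_{k,l}[a_k,a_l]\otimes[b_k,b_l],\qquad J=\sum_i(ad\,h_i\otimes1)\partial_ir .$$
Exchange the two tensor factors together with the variables $x,y$. This changes the sign of $r$. It fixes $I$, and it fixes $J$ because $r$ is $\mathfrak l$-invariant. Subtracting the two equations gives
$$(\partial_x+\partial_y)r=[\psi(x)\otimes1+1\otimes\psi(y),r]+\sum_i\big(h_i\otimes\partial_i\psi(y)-\partial_i\psi(x)\otimes h_i\big).$$
The right side is the derivative of $r^{\exp(\varepsilon\,ad\,\psi)}$ at $\varepsilon=0$.

Let $g$ solve $\partial_zg=-g\circ ad\,\psi$ with $g(\lambda,0)=1$. It is a gauge transformation. To first order, shifting $x$ and $y$ by $\varepsilon$ replaces $r$ by $r^{\exp(\varepsilon\,ad\,\psi)}$ and $g$ by $g\exp(-\varepsilon\,ad\,\psi)$. Since gauge transformations act on the left, $(\partial_x+\partial_y)r^g=0$. ∎
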